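\documentclass[12pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Aa}{{\mathcal A}}
\newcommand{\Bb}{{\mathcal B}}
\newcommand{\Gg}{{\mathcal G}}
\newcommand{\Hh}{{\mathcal H}}
\newcommand{\Pp}{{\mathcal P}}
\newcommand{\bE}{{\mathbf E}}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\bQ}{{\mathbf Q}}
\newcommand{\cc}{{\mathfrak c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\mathrm{Ad}}
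\newcommand{\ind}{\mathrm{ind}}
\newcommand{\dist}{\mathrm{dist}}

\title[Symmetry protected phases in three dimensions]{On the $C^*$-algebraic approach to symmetry protected phases in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
A symmetry protected phase of an interacting spin system is a deformation class of symmetric states on its $C^*$-algebra of observables. We construct an additive index with values in $H^4(G,U(1))$ for all such phases in three dimensions. The on-site symmetry group $G$ is arbitrary and may contain time reversal. For finite $G$ the index of the group cohomology state of a cocycle is the class of that cocycle, so different classes give different phases. The index comes from the $K$-theory of a net of von Neumann algebras at infinity, and time reversal is treated with the real structure of the standard form. For linear symmetries we also separate the group cohomology states in dimension four and, away from small primes, in every dimension.
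\end{abstract}

\maketitle

\section{Introduction}

Two gapped systems belong to the same topological phase if one can be deformed into the other without closing the gap or breaking the symmetry. For independent electrons Kellendonk \cite{Ke} places this deformation in the $C^*$-algebra of observables. Symmetries are then linear or anti-linear automorphisms of the algebra, time reversal is a real structure, and the stabilised phases are the elements of a $K$-group.

The first two steps make equally good sense for interacting systems. The last one fails, because the observable algebra of a spin system is a UHF algebra, whose $K$-theory sees neither the state nor the dimension of space. Chen, Gu, Liu and Wen \cite{CGLW} proposed group cohomology as a replacement. Given a finite symmetry group $G$ and a cocycle $\nu$ of degree $d+1$ with values in $U(1)$, they wrote down a symmetric state $\psi_\nu$ in dimension $d$, and argued that different cohomology classes give different phases. To prove this one needs an invariant which is defined for all states along an arbitrary deformation. Ogata constructed an index in $H^2(G,U(1))$ for $d=1$ (see \cite{O1,O3} and also \cite{KSY}), and Ogata \cite{O2} and Sopenko \cite{So1} an index in $H^3(G,U(1))$ for $d=2$. To our knowledge the problem has remained open for $d=3$.

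There is a reason why three dimensions are harder. A symmetry which is applied to a half space may leave an invertible state behind on the boundary. Invertible states of spin chains are all trivial. In the plane they are not classified, so an unknown group enters the problem. With time reversal this group even threatens the existence of the phases: an unknown planar state might provide a symmetric, invertible surface for $\psi_\nu$.

We solve the problem without determining this group. Our main result, Theorem~\ref{thm-main}, attaches to every $G$-invariant short range entangled state $\psi$ on $\Z^3$ an index
$$\ind(\psi)\in H^4(G,U(1)),$$
where the anti-linear elements of $G$ act on $U(1)$ by complex conjugation. The index is constant on phases, additive under stacking and natural in $G$, and $\ind(\psi_\nu)=[\nu]$. For finite $G$ the group $H^4(G,U(1))$ is therefore a direct summand of the classification of three dimensional phases. Theorem~\ref{thm-higher} concerns linear symmetries in higher dimensions. It shows that the states $\psi_\nu$ are separated by their classes if $d=4$, and for every $d$ if all prime divisors of $|G|$ exceed $\frac d2+1$.

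\subsection{Short description of the approach}
Divide a half space of $\Z^3$ into infinite cones which are labelled by $\Z^2$. In the representation of a state $\psi$ each cone generates a von Neumann algebra. If $\psi$ is short range entangled then this net of algebras is isomorphic, with bounded spread, to a tensor product of type~I factors. The symmetry is thereby turned into an action of $G$ by quantum cellular automata on a plane with infinite dimensional sites.

The groupoid of these automata has an algebraic $K$-theory. The corresponding space has only two non-zero homotopy groups: $\pi_1$, which is the unknown group, and $\pi_4=U(1)$. An action of $G$ defines a map from $BG$ into this space, twisted by complex conjugation. We show that the map obtained from $\psi_\nu$ comes from $\pi_4$ and is given by $\nu$. It remains to split off $\pi_4$ in a way which is compatible with addition and with complex conjugation.

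For linear symmetries this follows from the fact that Steenrod operations vanish on classes of low degree. For time reversal we have to know how complex conjugation acts on the $K$-theory spectrum, and here operator algebras are needed. We show that the automata which arise can be cut along a line once arbitrary factors are allowed on the sites. Passing to the standard forms of these factors brings us back to type~I, and replaces an automaton by its product with its complex conjugate. Since automorphisms have a canonical implementation in the standard form, this product is trivial in a coherent way. This determines the action of complex conjugation (Theorem~\ref{thm-conj}), and the degree argument applies again.

\subsubsection{Related approaches}
The idea of reading a phase from the action of the symmetry on a boundary, and the cocycle actions of Section~\ref{sec-cocycle}, are due to Else and Nayak \cite{EN}. For actions on the plane by circuits, an anomaly in $H^4(G,U(1))$ is constructed in \cite{KX,KaSh}. We do not know that the action obtained from a general state is of that kind.

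Kitaev conjectured that invertible phases form an $\Omega$-spectrum, and Kubota \cite{Ku} realised such a spectrum with gapped spin systems. Ji and Yang \cite{JY} obtained a spectrum of quantum cellular automata from algebraic $K$-theory. Jones, Sopenko and Thorngren \cite{JST} developed the theory with von Neumann algebras on the sites and related it to invertible states. The delooping in Section~\ref{sec-deloop} is a version of these results. We include a proof, by the method of Wagoner \cite{Wa}, because we also need it for factors which are not of type~I.

Sopenko \cite{So2} used canonical purification to show that the complex conjugate of an invertible state in the plane is its inverse. The use of the standard form in Section~\ref{sec-compare} goes back to this idea. His statement corresponds to the effect of Theorem~\ref{thm-conj} on $\pi_1$. The index requires the statement for the whole spectrum with its involution.

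\section{Symmetry protected phases of spin systems}

\subsection{Observable algebra and symmetries}
Let $d\ge2$. A spin system assigns to each $x\in\Z^d$ a full matrix algebra $A_x$. Its observable algebra is the $C^*$-algebra $A=\bigotimes_xA_x$. For $X\subset\R^d$ we denote by $A(X)$ the subalgebra belonging to $X\cap\Z^d$, and by $E_X:A\to A(X)$ the trace preserving conditional expectation.

A \emph{symmetry group} is a group $G$ with a homomorphism $\eps:G\to\Z_2=\{\pm1\}$. It acts \emph{on-site}, that is, by $*$-automorphisms $\beta_g$ which preserve every $A_x$. The automorphism $\beta_g$ is linear if $\eps(g)=1$ and anti-linear if $\eps(g)=-1$. A state $\psi$ is invariant if $\psi\circ\beta_g$ equals $\psi$ in the first case and $\overline\psi$ in the second. We write $\T=U(1)$, and $\T_\eps$ for $\T$ with the action $z\mapsto z^{\eps(g)}$. All groups, including $G$ and $\T$, are taken with the discrete topology.

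\subsection{Phases}
An \emph{interaction} is a uniformly bounded family $K=(K_x(t))$ of self-adjoint elements of $A$, for $x\in\Z^d$ and $t\in[0,1]$, which is piecewise continuous in $t$ and satisfies
$$\sup_{x,t}\ \dist\big(K_x(t),A(B_r(x))\big)=O(r^{-\infty}).$$
Here $B_r(x)$ is the ball of radius $r$ around $x$. We use the following standard consequences of the Lieb--Robinson bound \cite{NSY,KS}. The equation $\frac{d}{dt}\alpha_t(a)=i\sum_x[K_x(t),\alpha_t(a)]$, $\alpha_0=\id$, defines automorphisms $\alpha^K_t$ of $A$, and applying these or their inverses term by term to an interaction gives an interaction. The automorphisms $\alpha^K=\alpha_1^K$ are called \emph{locally generated}, and they form a group. For two interactions $K,K'$ one has
\begin{equation}\label{eq-ip}
\alpha^K=\alpha^{K'}\circ\alpha^{K''},\qquad K''_x(t)=(\alpha_t^{K'})^{-1}\big(K_x(t)-K'_x(t)\big).
\end{equation}
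We abbreviate $\|K_x\|=\sup_t\|K_x(t)\|$. If $\sum_x\|K_x\|<\infty$ then $\alpha^K$ is inner. The interaction is \emph{symmetric} if $\beta_g(K_x(t))=\eps(g)K_x(t)$. In that case $\alpha^K_t$ commutes with $\beta$.

\begin{definition}
A state is \emph{short range entangled} if it has the form $\omega\circ\alpha^K$ with a pure product state $\omega$. Neither $\omega$ nor $K$ need be symmetric. An \emph{SPT state} is a short range entangled state which is invariant.

Two SPT states $\psi_0,\psi_1$ are in the same \emph{phase} if there are invariant pure product states $\omega_0,\omega_1$ of auxiliary spin systems and a symmetric interaction $K$ such that
$$\psi_0\otimes\omega_0=(\psi_1\otimes\omega_1)\circ\alpha^K,$$
the two enlarged systems being identified equivariantly, site by site.
\end{definition}

This is the usual notion. Along a smooth symmetric path of gapped Hamiltonians the ground states are related by a symmetric interaction \cite{BMNS,MO}. The phases form an abelian monoid under the tensor product.

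\subsection{Group cohomology states}\label{sec-states}
Let $D$ be a countable $G$-set. An $m$-cochain on $D$ is an equivariant map $\nu:D^{m+1}\to\T_\eps$, and $\delta$ denotes the usual homogeneous coboundary. A cocycle has a class $[\nu]\in H^m(G,\T_\eps)$, obtained by pulling it back along an orbit map $G\to D$. If $D$ is free then the cochains on $D$ compute this cohomology.

Consider a set of vertices, each carrying a copy of $\ell^2(D)$. The group acts on-site by permuting the basis vectors, linearly or anti-linearly. Let $c=\sum c(\Delta)\Delta$ be a locally finite integral chain of ordered $k$-simplices in these vertices, with $k\le m$. Write $h_\Delta\in D^{k+1}$ for the labels of the basis vectors at the vertices of $\Delta$. A function of $h_\Delta$ with values in $\T$ is a diagonal unitary, so we may define the automorphism
$$\nu_c(s_1,\dots,s_{m-k})=\prod_\Delta\Ad\,\nu(s_1,\dots,s_{m-k},h_\Delta)^{c(\Delta)},\qquad s_i\in D .$$
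All these automorphisms commute. Directly from the definitions,
\begin{equation}\label{eq-Stokes}
\beta_g\,\nu_c(s_1,s_2,\dots)\,\beta_g^{-1}=\nu_c(gs_1,gs_2,\dots),\qquad (\delta\nu)_c=\delta(\nu_c)\,(\nu_{\partial c})^{\pm1}.
\end{equation}
Here $\delta(\nu_c)$ is the coboundary in the variables $s_i$, the sign depends only on $m-k$, and for $k=0$ the last factor is absent.

Now let $G$ be finite, $D=G$, and $\nu$ a cocycle of degree $d+1$. Fix a periodic triangulation of $\R^d$ with vertex set $\Z^d$, order the vertices lexicographically, and let $[\R^d]$ be the fundamental cycle. The \emph{group cohomology state} of \cite{CGLW} is
$$\psi_\nu=\omega_+\circ\nu_{[\R^d]}(e),$$
where $\omega_+$ is the product of the states given by the constant vector in $\ell^2(G)$. By (\ref{eq-Stokes}) the automorphism $\nu_{[\R^d]}(s)$ does not depend on $s$, and so it commutes with $\beta$. Thus $\psi_\nu$ is an SPT state.

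\section{Nets of von Neumann algebras and real structures}

\subsection{Nets and lattices}
All von Neumann algebras have separable predual, and their tensor products are spatial. A \emph{net} on $\Z^n$ is a $*$-algebra $N=\bigcup_IN(I)$. Here $I$ runs through the finite subsets of $\Z^n$, $N(I)$ is a von Neumann algebra generated by mutually commuting subalgebras $N_j$, $j\in I$, and the inclusions are unital and normal. An \emph{isomorphism} of nets is a $*$-isomorphism $\alpha$ for which there is an $r$, the spread, such that $\alpha$ and $\alpha^{-1}$ map the algebra of any $I$ normally into the algebra of the $r$-neighbourhood of $I$. Tensor products of nets are formed for each $I$ separately.

A net $M$ is a \emph{lattice} if the $M_j$ are factors and $M(I)=\bigotimes_{j\in I}M_j$. We allow $M_j=\C$. We write $M^{\otimes\infty}$ for the lattice of infinite tensor powers of the $M_j$ with respect to some faithful normal states. It satisfies $M\otimes M^{\otimes\infty}\cong M^{\otimes\infty}$.

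We use the splitting theorem of Ge and Kadison \cite{GK}: if $R$ is a factor and $R\otimes1\subset W\subset R\otimes R'$ are von Neumann algebras, then $W=R\otimes P$ for a von Neumann subalgebra $P$ of $R'$.

\subsection{The net at infinity}\label{sec-infinity}
From now on $n=d-1$. For $x_d>0$ put $p(x)=(x_1,\dots,x_n)/x_d$, and define the cones
$$C_j=\{x\in\R^d: x_d>0,\ p(x)\in j+[0,1)^n\},\qquad C_I=\bigcup_{j\in I}C_j .$$
Let $A_\infty$ be the union of the $A(C_I)$ over finite $I\subset\Z^n$. A state $\psi$ with GNS representation $\pi_\psi$ defines the net
$$N_\psi(I)=\pi_\psi(A(C_I))''.$$
If $\psi$ is invariant then $\beta$ extends to $N_\psi$. If $\omega$ is a pure product state then $N_\omega$ is a lattice of type~I factors.

A \emph{circuit} is a finite composition of automorphisms of $A_\infty$, each of which is a product of automorphisms of the algebras $A(C_I)$, where $I$ runs through the blocks of a partition of $\Z^n$ into sets of bounded diameter. The next lemma is a variant of the factorisation along cones in \cite{O2,NO}.

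\begin{lemma}\label{lem-circuit}
For every interaction $K$ there is a circuit $\gamma$ with the following property: for each finite $I$ there is a unitary $u\in A$ such that $\alpha^K=\Ad\,u\circ\gamma$ on $A(C_I)$. If $K$ is symmetric then $\gamma$ commutes with $\beta$.

Any circuit with this property extends, for every state $\psi$, to an isomorphism $N_{\psi\circ\alpha^K}\to N_\psi$.
\end{lemma}
\begin{proof}
Call an interaction, and the automorphism it generates, negligible if $\|K_x\|=O(|x|^{-\infty})$ on each $C_I$. The negligible automorphisms form a normal subgroup of the locally generated ones. They act on each $A(C_I)$ like inner automorphisms of $A$. To see this, apply (\ref{eq-ip}) with $K'_x=E_{\R^d\setminus C_I}K_x$. Then $\alpha^{K'}$ is the identity on $A(C_I)$. The norms $\|K_x-K_x'\|$ are summable, because a point $x$ either lies in a cone equal or adjacent to one of those of $C_I$, or has distance at least $c|x|$ from $C_I$, with $c>0$ depending on $I$.

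For $1\le i\le n$ and $e\in\{0,1\}$ let $\Pp_{i,e}$ be the partition of $\R^d$ into the half space $x_d\le0$ and the wedges
$$\{x:x_d>0,\ 2m+e\le p_i(x)<2m+e+2\},\qquad m\in\Z .$$
Let $P_{i,e}(x)$ be the piece containing $x$. We say that $K$ is subordinate to $\Pp_{i,e}$ if $K_x\in A(P_{i,e}(x))$ for all $x$.

Fix $i$. Apply (\ref{eq-ip}) with $K'_x=E_{P_{i,0}(x)}K_x$, and then apply it in the same way to the remainder $K''$, now using $\Pp_{i,1}$. This gives
$$\alpha^K=\alpha^{K^0}\circ\alpha^{K^1}\circ\alpha^{K^2}$$
with $K^0$ and $K^1$ subordinate to $\Pp_{i,0}$ and $\Pp_{i,1}$. The norm $\|K^2_x\|$ decays faster than any power of the distance from $x$ to the complement of $P_{i,e}(x)$, for both values of $e$. If $x\in C_I$ then one of these two distances is at least $c|x|$. So $K^2$ is negligible. If $K$ was symmetric, or subordinate to some $\Pp_{i',e'}$, then so are $K^0$ and $K^1$.

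We carry this out for $i=1,\dots,n$ in turn, and move the negligible factors to the left. The result is $\alpha^K=\eta\circ\gamma$ with $\eta$ negligible. The automorphism $\gamma$ is a composition of $2^n$ automorphisms, each of which preserves $A(C_I)$ for all $I$ in a partition of $\Z^n$ into cubes of side $2$. This proves the first two statements.

For the last one, note that $\pi_\psi\circ\alpha^K$ and $\pi_\psi\circ\gamma$ are unitarily equivalent on each $A(C_I)$. Hence $\gamma$ extends normally and injectively, and the extension is onto because $\gamma^{-1}$ has bounded spread.
\end{proof}

Choose a basis at each site. Let $\cc$ be the real structure on $A$ given by complex conjugation of matrix entries, and $\omega$ the product state of the first basis vectors. Then $(N_\omega)_j=B(\Hh_j)$, and $\cc$ is implemented by a conjugation of each $\Hh_j$.

\begin{definition}
A \emph{chart} for an SPT state $\psi$ is a circuit $\gamma$ which extends to an isomorphism $N_\psi\to N_\omega$. Its \emph{action at infinity} is the action $\rho_g=\gamma\beta_g\gamma^{-1}$ of $G$ on $N_\omega$.
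\end{definition}

Charts exist by Lemma~\ref{lem-circuit}, since any two pure product states differ by an on-site automorphism. A change of the bases is also an on-site automorphism, and can be absorbed in the chart.

\subsection{Stable groups of automorphisms}
Let $\bF$ be the symmetric monoidal groupoid of all lattices on $\Z^n$ and their isomorphisms. Let $\bQ$ be the groupoid whose objects are the lattices $M_j=B(\Hh_j)$, with a conjugation specified on each $\Hh_j$, and whose morphisms are all isomorphisms of nets. Each object of $\bQ$ has a real structure, which we again call $\cc$. The group $\Z_2$ acts on $\bQ$, trivially on objects and by $\alpha\mapsto\bar\alpha=\cc\alpha\cc$ on morphisms.

For each of the two groupoids fix a family of objects, called \emph{layers}, in which every object occurs, up to sitewise isomorphism, a continuum of times. Let $F$ and $Q$ be the direct limits of the automorphism groups of the finite tensor products of layers, under the maps $\alpha\mapsto\alpha\otimes\id$. We regard $Q$ as a subgroup of $F$, and we let $\Gg$ stand for either of them.

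For $0\le k\le n$ let $\Z^k\subset\Z^n$ be spanned by the first $k$ coordinates. For $k\ge1$ let $\Z^k_\pm$ be its halves $\pm j_k\ge0$. We denote by $\Gg^k$ the group of elements which are the identity outside some bounded neighbourhood of $\Z^k$, and define $\Gg^k_\pm$ in the same way. These are normal subgroups of $\Gg=\Gg^n$, and
$$\Gg^k_+\cap\Gg^k_-=\Gg^{k-1}.$$
We put $\Gg^k_\circ=\Gg^k_+\Gg^k_-$. This is the group of automorphisms which can be cut in two. It contains the on-site automorphisms of $\Gg^k$, in particular the exchanges of layers near $\Z^k$.

On a line everything can be cut. The argument is that of \cite{GNVW}.

\begin{lemma}\label{lem-line}
$\Gg^1_\circ=\Gg^1$.
\end{lemma}
\begin{proof}
An element of $\Gg^1$ can be viewed as an automorphism $\alpha$ of a lattice $M$ on $\Z$. Let $r$ be its spread. We have $M_{\le-r}\subset\alpha(M_{\le0})\subset M_{\le r}$, so the splitting theorem gives $\alpha(M_{\le0})=M_{\le-r}\otimes P$ with a factor $P\subset M((-r,r])$. Likewise $\alpha(M_{>0})=P'\otimes M_{>r}$. The factors $P$ and $P'$ generate $M((-r,r])$ as a tensor product. So if $M$ is of type~I then $P$ is too.

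Choose a factor $X$ with $P\otimes X\cong M((-r,0])\otimes X$. For $\Gg=Q$ take $X=B(\ell^2)$, and for $\Gg=F$ take an infinite tensor power of $P\otimes M((-r,0])$ with respect to a product state. Put $X$ at the origin of a new layer. Then
$$M_{\le0}\otimes X\xrightarrow{\ \alpha\otimes\id\ }M_{\le-r}\otimes P\otimes X\cong M_{\le0}\otimes X$$
is an element of $\Gg^1_-$ which agrees with $\alpha$ on $M_{\le-2r}$.
\end{proof}

\subsection{The standard form}\label{sec-standard}
We recall from \cite{Ha} that a factor $R$ acts on its standard Hilbert space $L^2(R)$, which has a conjugation $J$ such that $JRJ$ is the commutant of $R$. Every automorphism $\alpha$ has a canonical implementing unitary $U_\alpha$. It commutes with $J$, and $U_{\alpha\alpha'}=U_\alpha U_{\alpha'}$. These data are compatible with tensor products.

For a lattice $M$ let $L(M)$ be the object of $\bQ$ given by the spaces $L^2(M_j)$ with their conjugations $J$. It is generated by $M$ and $JMJ$. Let $\alpha:M\to M'$ be an isomorphism, $I$ a finite set, and $I^+$ a large neighbourhood of it. The algebra $M'(I^+)$ contains $\alpha(M(I))$ and is contained in $\alpha(M(I'))$ for some finite $I'$. By the splitting theorem $M'(I^+)=\alpha(M(I))\otimes P$, and therefore
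$$L^2(M'(I^+))\cong L^2(M(I))\otimes L^2(P).$$
It follows that $a\mapsto\alpha(a)$, $JaJ\mapsto J\alpha(a)J$ extends to an isomorphism $L(\alpha):L(M)\to L(M')$. It satisfies $\overline{L(\alpha)}=L(\alpha)$. We obtain a symmetric monoidal functor
$$L:\bF\to\bQ$$
which is equivariant for the trivial action of $\Z_2$ on $\bF$. It induces a homomorphism $L:F\to Q$ which respects all the subgroups defined above.

\section{$K$-theory of lattices}

Actions of $\Z_2$ on spaces and spectra are understood in the Borel sense: an equivariant map is an equivalence if the underlying map is one. We write $Z_{h\Z_2}$ for the homotopy orbits of $Z$.

\subsection{Definition and delooping}\label{sec-deloop}
Consider, in $\bQ$ or in $\bF$, the lattices which equal $\C$ outside a bounded neighbourhood of $\Z^k$. They form a symmetric monoidal groupoid, which has a connective algebraic $K$-theory spectrum. Let $Y_k(\Gg)$ be its infinite loop space. It is connected, since every object is absorbed by another one. By the group completion theorem \cite{MS,RW} the canonical map $B\Gg^k\to Y_k(\Gg)$ is acyclic, so that
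$$Y_k(\Gg)\simeq(B\Gg^k)^+$$
is the plus construction. The addition is induced by the tensor product. The construction is natural for symmetric monoidal functors, hence compatible with $L$ and with the action of $\Z_2$. We denote the universal cover of $Y_k(\Gg)$ by $Y_k^\circ(\Gg)$.

\begin{lemma}\label{lem-acyclic}
Let $k\ge1$.
\begin{enumerate}
\item The groups $\Gg^k_\pm$ are acyclic.
\item $\Gg$ acts trivially on the homology of $\Gg^{k-1}$.
\item $\Gg^k_\circ$ is perfect and is the commutator subgroup of $\Gg^k$. Hence $Y_k^\circ(\Gg)\simeq(B\Gg^k_\circ)^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A finitely generated subgroup $\Gamma\subset\Gg^k_+$ acts on a lattice $M$ which lives near $\Z^k_+$. Let $M'$ be the tensor product of the translates of $M$ by $1,2,3,\dots$ steps in the $k$-th direction. At each site this is a finite product. Placing $M'$ on a new layer we obtain a homomorphism $f:\Gamma\to\Gg_+^k$. Translation by one step is an equivariant isomorphism $M\otimes M'\cong M'$. An isomorphism between lattices on disjoint layers gives, together with its inverse, an automorphism exchanging them. Therefore $f$ is conjugate in $\Gg^k_+$ to $i\otimes f$, where $i$ is the inclusion of $\Gamma$.

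Take homology with coefficients in a field, and suppose that the reduced homology of $\Gg^k_+$ vanishes below degree $m$. A class of degree $m$ is then primitive, so it has the form $i_*x$ for a primitive class $x$ of some $\Gamma$. Now $f_*x=i_*x+f_*x$ shows that it is zero. The same proof applies to $\Gg^k_-$.

(2) Let $\alpha\in\Gg$ and let $\Gamma\subset\Gg^{k-1}$ be finitely generated. Let $s\in\Gg^{k-1}$ exchange the support of $\Gamma$ with a copy of it on layers which $\alpha$ does not touch. Then $\alpha$ commutes with $s\Gamma s$. So on $\Gamma$ conjugation by $\alpha$ agrees with conjugation by $\alpha s\alpha^{-1}s\in\Gg^{k-1}$.

(3) Modulo $\Gg^k_\circ$ any two elements can be moved to disjoint layers, where they commute. The group $\Gg^k_\circ$ is perfect by (1).
\end{proof}

\begin{prop}\label{prop-deloop}
For $k\ge1$ there is an equivalence $Y_{k-1}(\Gg)\simeq\Omega Y_k^\circ(\Gg)$, compatible with $L$ and with the action of $\Z_2$.
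\end{prop}
\begin{proof}
The projection $\Gg^k_\circ\to\Gg^k_\circ/\Gg^k_-=\Gg^k_+/\Gg^{k-1}$ has acyclic kernel. Hence $Y_k^\circ(\Gg)\simeq B(\Gg^k_+/\Gg^{k-1})^+$. Map the fibration
\begin{equation}\label{eq-fib}
B\Gg^{k-1}\to B\Gg^k_+\to B(\Gg^k_+/\Gg^{k-1})
\end{equation}
to the one obtained by applying the functorial plus construction to its total space and base. The new total space is contractible, so the new fibre is $\Omega Y_k^\circ(\Gg)$. By Lemma~\ref{lem-acyclic}(2) and Zeeman's comparison theorem the map of fibres is a homology isomorphism. It induces a homology isomorphism $Y_{k-1}(\Gg)\to\Omega Y_k^\circ(\Gg)$ of connected $H$-spaces, which is an equivalence. Every step is natural.
\end{proof}

We abbreviate $Y_k=Y_k(Q)$ and $Y_k^\circ=Y_k^\circ(Q)$. The elements of $Q^0$ are inner, so there is a central extension
\begin{equation}\label{eq-ext}
1\to\T\to U\to Q^0\to1 .
\end{equation}
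The group $U$ is a directed union of unitary groups of infinite dimensional Hilbert spaces. These are acyclic as discrete groups, by a theorem of de la Harpe and McDuff \cite{HM}. Thus (\ref{eq-ext}) identifies $Y_0=Y_0^\circ$ with $K(\T,2)$. By Lemma~\ref{lem-line} the spaces $Y_1(\Gg)$ are simply connected. Proposition~\ref{prop-deloop} now gives the following.

\begin{cor}\label{cor-pi}
We have $\pi_{k+2}Y_k=\T$, with $\Z_2$ acting by complex conjugation. The groups $\pi_iY_k$ vanish for $i=k$, for $i=k+1$ and for $i>k+2$. In particular $Y_2^\circ\simeq K(\T,4)$.
\end{cor}

We denote by $\iota:K(\T,k+2)\to Y_k^\circ$ the $(k+1)$-connected cover, and also its composition with $Y_k^\circ\to Y_k$.

\subsection{The class of an action}\label{sec-class}
For a $\Z_2$-space $Z$ let $[BG,Z]_\eps$ be the set of homotopy classes of lifts of $B\eps:BG\to B\Z_2$ to $Z_{h\Z_2}$. For $Z=K(\T,m)$ this is $H^m(G,\T_\eps)$. For $Y_k$ and $Y_k^\circ$ it is an abelian group, a twisted generalised cohomology group of $BG$.

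Let $\rho$ be an action of $G$ on an object of $\bQ$ which lives near $\Z^k$, with $\rho_g$ linear or anti-linear according to $\eps(g)$. Place the object on a layer, and let the anti-linear elements act by $\cc$ on the other layers. This gives a homomorphism $G\to Q^k\rtimes\Z_2$ over $\eps$, and hence a class $[\rho]\in[BG,Y_k]_\eps$. More generally, let $Q^k_\circ\subset Q'\subset Q^k$ be a subgroup which is invariant under $\Z_2$. If $\rho$ takes values in $Q'\rtimes\Z_2$ then it has a class with values in the covering space of $Y_k$ which belongs to $Q'$. This class is unchanged when $\rho$ is conjugated by an element of $Q'$. It is natural in $G$, and
$$[\rho\otimes\rho']=[\rho]+[\rho'].$$

\begin{lemma}\label{lem-onsite}
For $k\ge1$ an on-site action has class $0$ in $[BG,Y_k^\circ]_\eps$. The same holds for $k=0$ if the action lifts to $U\rtimes\Z_2$.
\end{lemma}
\begin{proof}
For $k\ge 1$ the action is a tensor product of two actions with values in $Q^k_\pm\rtimes\Z_2$. The groups $Q^k_\pm$ and $U$ are acyclic.
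\end{proof}

\subsection{The class of a cocycle action}\label{sec-cocycle}
Consider a set of vertices with positions in a bounded neighbourhood of $\Z^k$ in $\Z^n$, finitely many at each position. Let $c$ be a $k$-cycle in these vertices whose simplices have bounded diameter. For $k\ge1$ let $c_+$ be the part of $c$ made of the simplices whose first vertex has $j_k\ge0$. Then $\partial c_+$ is a cycle of the same kind near $\Z^{k-1}$. We define $\deg c=\deg\partial c_+$, and for $k=0$ we let $\deg c$ be the sum of the coefficients. Up to sign, $\deg c$ is the class of $c$ in the top locally finite homology of $\R^k$.

Let $G$ be countable, $\nu$ a cocycle of degree $k+2$ on a countable $G$-set $D$, and $s\in D$. By (\ref{eq-Stokes}),
$$\rho^{\nu,c}_g=\nu_c(s,gs)\,\beta_g$$
is an action of $G$ on the lattice which has $B(\ell^2(D))$ at each vertex. For $k\ge1$ the automorphisms $\nu_c(\cdots)$ lie in $Q^k_\circ$, as one sees by cutting $c$. So in all cases the action has a class in $[BG,Y_k^\circ]_\eps$.

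\begin{prop}\label{prop-cocycle}
$[\rho^{\nu,c}]=\pm\deg(c)\,\iota_*[\nu]$, with a sign which depends only on $k$.
\end{prop}
\begin{proof}
\emph{Step 1: the class depends only on $[\nu]$ and $c$.} A change of $s$ to $s'$ conjugates the action by $\nu_c(s,s')^{\pm1}$. Pulling $\nu$ back to a product $D\times D'$ tensors the action with an on-site permutation action, whose class is zero. Multiplying $\nu$ by $\delta\mu$ conjugates the action by $\mu_c(s)^{\pm1}$, by (\ref{eq-Stokes}). Two cocycles on $D$ and $D'$ with the same class differ by a coboundary on the free $G$-set $D\times D'\times G$. We thus have a map
$$\Phi_c:H^{k+2}(G,\T_\eps)\to[BG,Y_k^\circ]_\eps$$
which is natural in $(G,\eps)$ and sends $0$ to $0$.

\emph{Step 2: $\Phi_c$ is given by a map of coefficients.} Let $\Lambda\subset\T$ be a countable subgroup, and put $Z=K(\Lambda,k+2)_{h\Z_2}$. The theorem of Kan and Thurston \cite{KT} provides, functorially for every pointed connected countable simplicial set, an acyclic map to it from the classifying space of a countable group. Acyclic maps induce isomorphisms in twisted generalised cohomology. We apply $\Phi_c$ to the group which belongs to $Z$ and to the fundamental class of $Z$. The result descends to $Z$, that is, it comes from an equivariant map $\theta:K(\Lambda,k+2)\to Y_k^\circ$.

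A class $x\in H^{k+2}(G,\Lambda_\eps)$ is represented by a map $BG\to Z$. Applying the functor of Kan and Thurston to this map, and using the naturality of $\Phi_c$, we find $\Phi_c(x)=\theta_*x$. The case $G=\Z_2$, $x=0$ shows that $\theta$ can be taken to be pointed. By Corollary~\ref{cor-pi} the space of pointed maps $K(\Lambda,k+2)\to Y_k^\circ$ is equivalent to the discrete set $\mathrm{Hom}(\Lambda,\T)$. Hence there is a homomorphism $\varphi_c:\Lambda\to\T$ such that
$$\Phi_c(x)=\iota_*(\varphi_c)_*x$$
for all $(G,\eps)$ and all $x$. Every cocycle on $D$ takes its values in some such $\Lambda$. So it remains to show that $\varphi_c(\lambda)=\lambda^{\pm\deg c}$.

For $k=0$ the cocycle identity shows that the unitaries and anti-unitaries which define $\rho^{\nu,c}$ form a projective representation with multiplier $\nu^{\pm\deg c}$. This is the claim in that case.

\emph{Step 3: $\varphi_c=(\varphi_{\partial c_+})^{\pm1}$ for $k\ge1$.} Let $H=\Z^{k+1}$, and let $\nu'$ be a $\Lambda$-valued cocycle of degree $k+1$ on $H$ which takes the value $\lambda$ on the fundamental class of the torus $BH$. Take $G=D=\Z\times H$, $\eps=1$, $s=0$, and the cup product
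$$\nu\big((m_0,h_0),\dots,(m_{k+2},h_{k+2})\big)=\nu'(h_1,\dots,h_{k+2})^{m_1-m_0}.$$
Up to an on-site tensor factor, $\rho^{\nu,c}$ is the action in which $H$ acts on-site and the generator of $\Z$ acts by $\nu'_c(0)$. Let $f_0:H\to Q^k_+$ be the on-site action on the vertices in a half space which contains $c_+$, and let $b=\nu'_{c_+}(0)$. Modulo $Q^k_-$ the action of $G$ is given by $f_0$ and $b$. Put $f_1=bf_0b^{-1}$. By (\ref{eq-Stokes}),
\begin{equation}\label{eq-f1}
f_1(h)=\nu'_{\partial c_+}(0,h)^{\pm1}f_0(h).
\end{equation}

Any two homomorphisms $f,f':H\to Q^k_+$ which agree modulo $Q^{k-1}$ give two lifts of the same map in the fibration (\ref{eq-fib}). After the plus construction these are two null homotopies of one map $BH\to Y_k^\circ$. Their difference is a map
$$\partial(f,f'):BH\to\Omega Y_k^\circ\simeq Y_{k-1},$$
which is natural in $H$. If $f$ and $f'$ take values in $Q^{k-1}$, it is $[f']-[f]$. It does not change if $f$ and $f'$ are tensored with one and the same homomorphism into $Q^k_+$ on other layers. Indeed, the difference map for the universal such homomorphism is defined on $BH\times BQ^k_+$, and the second factor is acyclic. We may therefore discard the part of $f_0$ which is far from $\Z^{k-1}$. Then (\ref{eq-f1}), Lemma~\ref{lem-onsite} and Step~2 give
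$$\partial(f_0,f_1)=\pm\iota_*(\varphi_{\partial c_+})_*[\nu'].$$

On the other hand, conjugation by $b$ is a homotopy from $Bf_0$ to $Bf_1$. It covers the map $S^1\times BH\to Y_k^\circ$ which represents $\Phi_c[\nu]$. So $\partial(f_0,f_1)$ is, up to sign, the slant product of $\Phi_c[\nu]$ with the circle. By Step~2 this equals $\pm\iota_*(\varphi_c)_*[\nu']$.

The top cell of the torus $BH$ splits off stably, and $Y_{k-1}$ is an infinite loop space. Hence $\iota_*$ is injective on $H^{k+1}(H,\T)=\pi_{k+1}Y_{k-1}$. We conclude that $\varphi_c(\lambda)=\varphi_{\partial c_+}(\lambda)^{\pm1}$.
\end{proof}

\begin{cor}\label{cor-state}
The state $\psi_\nu$ has a chart whose action at infinity takes values in $Q^n_\circ\rtimes\Z_2$ and has class $\pm\iota_*[\nu]\in[BG,Y^\circ_n]_\eps$. The sign does not depend on $G$ or $\nu$.
\end{cor}
\begin{proof}
Use a real orthonormal basis of $\ell^2(G)$ which begins with the constant vector, so that $\omega=\omega_+$. Let $c'$ be the part of $[\R^d]$ made of the simplices in $\{x_d>0\}$ whose image under $p$ has diameter less than $1$. Then $\gamma=\nu_{c'}(e)$ is a circuit. All but finitely many of the simplices which meet a given $C_I$ belong to $c'$. So $\gamma$ is a chart, by the last statement of Lemma~\ref{lem-circuit}.

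The cycle $c=\partial c'$ has finitely many vertices in each cone. A generic ray from the origin into $\{x_d>0\}$ starts outside $c'$ and ends inside it, so its intersection number with $c$ is $\pm1$. This means that $\deg c=\pm1$. By (\ref{eq-Stokes}),
$$\gamma\beta_g\gamma^{-1}=\nu_{c'}(e)\,\nu_{c'}(g)^{-1}\beta_g=\nu_c(e,g)^{\pm1}\beta_g .$$
This is the tensor product of $\rho^{\nu,\pm c}$ with an on-site action on the remaining spins.
\end{proof}

\section{Comparing complex conjugation with inversion}\label{sec-compare}

In this section $d=3$ and $n=2$. Let
$$Q'=Q\cap F^2_\circ$$
be the group of automorphisms of type~I lattices which can be cut after adding arbitrary factors. It contains $Q^2_\circ$. It is invariant under complex conjugation, since the added factors can be replaced by their conjugates.

\subsection{Cutting a circuit}
A circuit can be cut as an automorphism of $A_\infty$, but the two halves need not extend to the von Neumann algebras. The next proposition repairs this.

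\begin{prop}\label{prop-cut}
If a circuit $\theta$ extends to an automorphism of $N_\omega$, then this automorphism lies in $Q'$.
\end{prop}
\begin{proof}
Write $M=N_\omega$, and $M_{\le h}$ for its part over the half plane $j_2\le h$.

\emph{Step 1.} Omit from $\theta$ all blocks which are not contained in $j_2\le h$. We obtain an automorphism $\theta_-$, of bounded spread, of the part of $A_\infty$ over this half plane. It agrees with $\theta$ on the cones with $j_2\le h-R$, for a constant $R$. For $i\in\Z$ put
$$\Aa_i=\pi_\omega\big(\theta_-(A(C_{\{i\}\times(h-R,h]}))\big)''.$$
These algebras commute with each other and with the type~I factors $\theta(M_j)$, $j_2\le h-R$. Together with these factors they generate $M_{\le h}$, with bounded spread. So they form a net $\Aa$ on $\Z$, and $\theta$ extends to an isomorphism
\begin{equation}\label{eq-bdry}
M_{\le h-R}\otimes\Aa\to M_{\le h}.
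\end{equation}
Every $\Aa(I)$ is a factor, because its centre commutes with all of $M_{\le h}$.

Take $h=0$. Let $\Aa'$ be the net obtained in the same way from $\theta^{-1}$ and $h=-R$, with $R$ large enough for both circuits. Composing the two isomorphisms gives an isomorphism $M_{\le-2R}\otimes\Aa'\otimes\Aa\to M_{\le0}$ which is the identity on $M_{\le-2R}$. Passing to relative commutants, we identify $\Aa'\otimes\Aa$ with a lattice $\Bb$ of type~I factors on $\Z$. Let $r\geq1$ bound the spread of this identification.

\emph{Step 2.} Put $c_m=10rm$ for $m\in\Z$, and
$$X_m=\Aa'([c_m-2r,c_m+2r]),\qquad B_m=\Bb([c_m-r,c_m+r]).$$
The factors $X_m$ lie over disjoint intervals of $\Bb$, so they form a lattice $X$. The subalgebra $X\otimes\Aa$ of $\Bb$ contains all $B_m$. Let $W_m$ be generated by $B_m$, by $B_{m+1}$, by the $\Aa_i$ with $c_m\le i<c_{m+1}$, and by the $\Aa'_i$ with $i$ in the same range and within $2r$ of $c_m$ or $c_{m+1}$. Then $W_m\subset\Bb([c_m-r,c_{m+1}+r])$, and therefore
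$$W_m=B_m\otimes P_m\otimes B_{m+1},\qquad P_m\subset\Bb((c_m+r,c_{m+1}-r)).$$
The $W_m$ generate $X\otimes\Aa$. Each $P_m$ is a factor, since its centre is central in $X\otimes\Aa$. The algebras $B_m\otimes P_m$ lie over disjoint intervals of $\Bb$. So they form a lattice $P$, and $X\otimes\Aa\cong P$.

\emph{Step 3.} Let $M'$ be the part of $M$ over the strip $-R<j_2\le0$, viewed as a lattice on $\Z$. Put $Z=X^{\otimes\infty}\otimes P^{\otimes\infty}\otimes M'^{\otimes\infty}$. Then
$$M'\otimes Z\cong Z\cong P\otimes Z\cong\Aa\otimes X\otimes Z\cong\Aa\otimes Z .$$
Combining this with (\ref{eq-bdry}) we obtain an automorphism
$$M_{\le0}\otimes Z=M_{\le-R}\otimes M'\otimes Z\cong M_{\le-R}\otimes\Aa\otimes Z\cong M_{\le0}\otimes Z .$$
It is an element of $F^2_-$ which agrees with $\theta$ on $M_{\le-R}$. Hence $\theta\in F^2_-F^2_+$.
\end{proof}

\subsection{Complex conjugation on $K$-theory}
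Let $\Pi=Q'/Q^2_\circ\subset\pi_1Y_2$, and let $Y$ be the corresponding covering space of $Y_2$. It is the infinite loop space of a spectrum $\bE^\cc$ with $\Z_2$-action, namely the cover of $K(\bQ)$ with
$$\pi_1=\Pi,\qquad\pi_4=\T$$
and no other homotopy groups. We write $\bE$ for the same spectrum with the trivial action. Let $S^\sigma$ be the circle on which $\Z_2$ acts by a reflection.

\begin{theorem}\label{thm-conj}
There is an equivariant equivalence $\bE\wedge S^{1-\sigma}\simeq\bE^\cc$.
\end{theorem}
\begin{proof}
Consider the equivariant maps
\begin{equation}\label{eq-norm}
\bE\xrightarrow{\ \mathrm{tr}\ }\bE\wedge(\Z_2)_+\xrightarrow{\ a\ }\bE^\cc .
\end{equation}
The middle term is $\bE\vee\bE$ with the summands exchanged. The transfer $\mathrm{tr}$ is the diagonal, and $a$ is the equivariant map which is the identity on the first summand. Dualising the cofibration $(\Z_2)_+\to S^0\to S^\sigma$ shows that the cofibre of $\mathrm{tr}$ is $\bE\wedge S^{1-\sigma}$. The first summand maps to this cofibre by an equivalence of underlying spectra. So it suffices to prove that $a\circ\mathrm{tr}$ is equivariantly null homotopic. Then $a$ factors through the cofibre, and the induced map is an equivalence.

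For $K(\bQ)$ in place of $\bE$, the maps (\ref{eq-norm}) are induced by the diagonal functor $\bQ\to\bQ\times\bQ$ and by the functor $(\alpha,\alpha')\mapsto\alpha\otimes\bar\alpha'$. The latter is made equivariant by the flip of the tensor factors. Now the standard Hilbert space of $B(\Hh)$ is $\Hh\otimes\Hh$, and $J$ is the flip composed with the given conjugation. So the composite functor is the restriction of $L$ to $\bQ$, as an equivariant symmetric monoidal functor.

Let $\bF^\circ$ and $\bQ^\circ$ be the simply connected covers of $K(\bF)$ and $K(\bQ)$. By the definition of $Q'$, the map $\bE\to K(\bF)$ vanishes on $\pi_1$, so it lifts to $\bF^\circ$. Hence $a\circ\mathrm{tr}$ is the composition
$$\bE\to\bF^\circ\xrightarrow{\ L\ }\bQ^\circ\to\bE^\cc .$$
Here we use that an equivariant map from the connected spectrum $\bE$ to $K(\bQ)$ has at most one lift to $\bE^\cc$, because the fibre of $\bE^\cc\to K(\bQ)$ is concentrated in degree $0$.

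We show that the middle map is equivariantly null. By Corollary~\ref{cor-pi} its target is an Eilenberg--MacLane spectrum, so the map is a class
$$\ell\in H^4_{\Z_2}(\bF^\circ;\T)$$
in Borel cohomology, with $\Z_2$ acting on $\T$ by conjugation. By Proposition~\ref{prop-deloop} and Lemma~\ref{lem-line}, the infinite loop space of $\Sigma^{-2}\bF^\circ$ is the connected space $Y_0(F)$. The counit $\Sigma^\infty Y_0(F)\to\Sigma^{-2}\bF^\circ$ is bijective on $\pi_1$ and onto on $\pi_2$. Its cofibre is $2$-connected, so it induces an injection on $H^2_{\Z_2}(-;\T)$. Thus $\ell$ is determined by the equivariant map $L:Y_0(F)\to Y_0=K(\T,2)$, and hence by the restriction of that map to $BF^0$.

This restriction is the class of the extension $\T\to U\rtimes\Z_2\to Q^0\rtimes\Z_2$, pulled back to $F^0\times\Z_2$. The pulled back extension splits. Indeed, an element $\alpha\in F^0$ is an automorphism of a single factor $M(I)$, and $L(\alpha)=\Ad\,U_\alpha$. The map $\alpha\mapsto U_\alpha$ is a homomorphism $F^0\to U$ whose values commute with $J$. So $\ell=0$.
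\end{proof}

\subsection{Splitting off the circle}

\begin{lemma}\label{lem-op}
Let $\Gamma$ be an abelian group. Every stable cohomology operation $H^*(-;\Gamma)\to H^{*+4}(-;\T)$ has the form
$$x\mapsto Sq^4(\chi_2x)+P^1(\chi_3x),$$
with homomorphisms $\chi_p:\Gamma\to\Z/p$, the groups $\Z/p$ being regarded as subgroups of $\T$.
\end{lemma}
\begin{proof}
As $\T$ is divisible, these operations are the characters of the stable homology group
$$H_4(H\Gamma;\Z)=H_4(H\Z;\Gamma).$$
By \cite{EM} we have $H_3(H\Z;\Z)=0$ and $H_4(H\Z;\Z)=\Z/2\oplus\Z/3$, and the two summands are detected by $Sq^4$ and $P^1$. So the group in question is $\Gamma/2\oplus\Gamma/3$.
\end{proof}

\begin{theorem}\label{thm-split}
There is a pointed equivariant map $\kappa:Y\to K(\T,4)$ which is the identity on $\pi_4$ and is additive up to equivariant homotopy.
\end{theorem}
\begin{proof}
Let $BY$ be the infinite loop space of $\Sigma\bE^\cc$. There is an equivariant fibre sequence
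$$K(\T,5)\to BY\to K(\Pi,2)\xrightarrow{\ k^\cc\ }K(\T,6).$$
Let $k$ be the $k$-invariant of $\bE$, which is an operation as in Lemma~\ref{lem-op}. By Theorem~\ref{thm-conj}, the map $k^\cc$ is obtained from $k:K(\Pi,3)\to K(\T,7)$ by taking pointed maps from $S^\sigma$.

For a pointed simply connected space $Z$ let $P(Z)\to Z$ be the second stage of the bar construction of $\Omega Z$. This is the mapping cone of the Hopf construction $\Omega Z*\Omega Z\to\Sigma\Omega Z$, and it is functorial in $Z$. It is obtained from a suspension by attaching a cone, so all triple products in its reduced cohomology vanish.

We claim that $k^\cc$ is equivariantly null on $P=P(K(\Pi,2))$. The map $P\to K(\Pi,2)$ corresponds to a class
$$x\in\tilde H^3_{\Z_2}(P\wedge S^\sigma;\Pi)$$
with untwisted coefficients, and we have to show that $k(x)=0$. The term $Sq^4(\chi_2x)$ vanishes because $x$ has degree $3$. With coefficients $\Z/3$, Borel cohomology injects into ordinary cohomology. There $\chi_3x$ is the suspension of a class $y\in H^2(P;\Z/3)$, and $P^1y=y^3=0$. This proves the claim.

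Let $Z'$ be the pullback of $BY$ to $P$. By the claim it is equivariantly a product, so there is an equivariant map $Z'\to K(\T,5)$ which is the identity on the fibre. By functoriality $P(BY)$ maps to $Z'$. Let $\kappa$ be adjoint to
$$\Sigma Y\to P(BY)\to Z'\to K(\T,5).$$
It is the identity on $\pi_4$. Its adjoint extends over the mapping cone of the Hopf construction, and this says that $\kappa$ is additive.
\end{proof}

\section{Invariants of symmetry protected phases}

\subsection{The index in three dimensions}
Let $\psi$ be an SPT state on $\Z^3$, $\gamma$ a chart, and $\rho$ its action at infinity. For linear $g$ the automorphism $\rho_g$ is a circuit. For anti-linear $g$ the automorphism
$$\rho_g\cc=\gamma\,(\beta_g\gamma^{-1}\beta_g^{-1})\,(\beta_g\cc)$$
is a circuit. By Proposition~\ref{prop-cut}, $\rho$ takes values in $Q'\rtimes\Z_2$, and so it has a class $[\rho]\in[BG,Y]_\eps$. We fix a map $\kappa$ as in Theorem~\ref{thm-split} once and for all, and define
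$$\ind(\psi)=\pm\kappa_*[\rho]\in H^4(G,\T_\eps),$$
with the sign from Corollary~\ref{cor-state}.

\begin{theorem}\label{thm-main}
Let $(G,\eps)$ be any symmetry group. The index of an SPT state on $\Z^3$ does not depend on the chart, and it has the following properties.
\begin{enumerate}
\item $\ind(\psi\otimes\psi')=\ind(\psi)+\ind(\psi')$, and product states have index $0$.
\item States in the same phase have the same index.
\item If the action is pulled back along a homomorphism $f:H\to G$, then the index becomes $f^*\ind(\psi)$.
\item If $G$ is finite then $\ind(\psi_\nu)=[\nu]$ for every cocycle $\nu$ of degree $4$.
\end{enumerate}
\end{theorem}
\begin{proof}
Two charts $\gamma,\gamma'$ differ by the circuit $\gamma'\gamma^{-1}$, which extends to an automorphism of $N_\omega$. By Proposition~\ref{prop-cut} the two actions are conjugate by an element of $Q'$, so they have the same class.

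(1) The tensor product of two charts is a chart, and $\kappa$ is additive. A product state has an on-site chart, and Lemma~\ref{lem-onsite} applies.

(2) By (1) we may assume that $\psi_0=\psi_1\circ\alpha^K$ with $K$ symmetric. Lemma~\ref{lem-circuit} provides a circuit $\gamma$ which commutes with $\beta$ and extends to an isomorphism $N_{\psi_0}\to N_{\psi_1}$. If $\gamma_1$ is a chart for $\psi_1$, then $\gamma_1\gamma$ is a chart for $\psi_0$ with the same action at infinity.

(3) The class $[\rho]$ is natural, and $\kappa$ does not depend on $G$.

(4) This follows from Corollary~\ref{cor-state}, because $\kappa\circ\iota$ is equivariantly homotopic to the identity of $K(\T,4)$.
\end{proof}

\begin{cor}\label{cor-summand}
Let $G$ be finite and $d=3$. The states $\psi_\nu$ and $\psi_{\nu'}$ are in the same phase if and only if $[\nu]=[\nu']$. The monoid of phases is the direct sum of $H^4(G,\T_\eps)$ and the monoid of phases of index $0$.
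\end{cor}
\begin{proof}
By Theorem~\ref{thm-main} it suffices to show that $[\nu]\mapsto\psi_\nu$ is a well defined homomorphism into the monoid of phases. If two cocycles on a finite free $G$-set differ by $\delta\mu$, then by (\ref{eq-Stokes}) their states differ by the automorphism $\mu_{[\R^3]}$. Since the $G$-set is free, $\mu=e^{im}$ for a real function $m$ with $m(gs_0,\dots,gs_3)=\eps(g)m(s_0,\dots,s_3)$. So this automorphism is generated by a symmetric interaction. We apply this to the $G$-set $G$. We also apply it to the $G$-set $G\times G$ and the two cohomologous cocycles whose states are $\psi_\nu\otimes\psi_{\nu'}$ and $\psi_{\nu\nu'}\otimes\omega_+$.
\end{proof}

Table~\ref{tab-ex} lists some of these groups, as computed in \cite{CGLW}. Its first line concerns a state with one qubit per site, whose wave function has only the values $\pm1$. This state is separated from all product states by time reversal symmetry alone.

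\begin{table}[ht]
\caption{Values of the index in three dimensions. All of them occur. The generator of $\Z_2^T$ is anti-linear, and the other factors act linearly.}
\label{tab-ex}
\begin{center}
\begin{tabular}{|l|c|}
\hline
Symmetry group & $H^4(G,\T_\eps)$\\
\hline\hline
$\Z_2^T$ & $\Z_2$\\
$\Z_2\times\Z_2^T$ & $\Z_2^3$\\
$\Z_2\times\Z_2\times\Z_2^T$ & $\Z_2^9$\\
$\Z_l\times\Z_m$ & $\Z_{\gcd(l,m)}^2$\\
\hline
\end{tabular}
\end{center}
\end{table}

\subsection{Linear symmetries in higher dimensions}

\begin{theorem}\label{thm-higher}
Let $d\ge2$, let $G$ be finite, and let $\eps$ be trivial. Suppose that the states $\psi_\nu$ and $\psi_{\nu'}$ on $\Z^d$ are in the same phase.
\begin{enumerate}
\item The classes $[\nu]$ and $[\nu']$ take the same value on every closed stably framed $(d+1)$-manifold which is mapped to $BG$.
\item If every prime divisor of $|G|$ exceeds $\frac d2+1$, then $[\nu]=[\nu']$.
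\item If $d=4$, then $[\nu]=[\nu']$.
\end{enumerate}
\end{theorem}
\begin{proof}
The proof of Theorem~\ref{thm-main}(1),(2), with $Q$ in place of $Q'$, shows that the class in $[BG,Y_{d-1}]$ of the action at infinity is an invariant of the phase. Put $x=[\nu]-[\nu']$. By Corollary~\ref{cor-state} we have $\iota_*x=0$ in $[BG,Y_{d-1}]$.

(1) The top cell of a closed connected stably framed $(d+1)$-manifold $W$ splits off stably. So $\iota_*$ is injective on $H^{d+1}(W;\T)=\pi_{d+1}Y_{d-1}$, and $x$ vanishes on $W$.

(2) The stable stems $\pi_i^s$ have no $p$-torsion for $0<i<2p-3$. The assumption thus gives $\tilde H_*(BG;\pi_i^s)=0$ for $0<i<d$. By the Atiyah--Hirzebruch spectral sequence every class in $H_{d+1}(G;\Z)$ is then represented by a stably framed manifold. Since $H^{d+1}(G,\T)$ is the character group of $H_{d+1}(G;\Z)$, the claim follows from (1).

(3) By Corollary~\ref{cor-pi} the homotopy groups of $Y_3$ lie in degrees $1$, $2$ and $5$. The kernel of $\iota_*$ on $H^5(G,\T)$ is therefore the image of $H^1(G;\pi_2Y_3)$ under a stable operation of degree $4$. (The remaining part of the source consists of constant maps, which have image zero.) By Lemma~\ref{lem-op} this operation vanishes on classes of degree $1$.
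\end{proof}

We end with two remarks on the scope of the results.

1) We do not claim that the index is complete. The class $[\rho]$ has a second component in $H^1(G,\Pi)$, and we have not determined $\Pi$. Field theory predicts that $\Pi\cong\Z$, generated by the $E_8$ phase \cite{Ka,FH}. For finite $G$ the second component would then vanish if all symmetries are linear, and contribute one further $\Z_2$ otherwise.

2) The same prediction indicates that Theorem~\ref{thm-main} has no analogue in dimension four. For $G=\Z_3$ it gives the group of phases $\Z_9$, which does not contain $H^5(G,\T)=\Z_3$ as a direct summand. In our proof the obstruction would appear as the operation $P^1$, which does not vanish on classes of degree $2$.

\begin{thebibliography}{99}

\bibitem{BMNS} S.~Bachmann, S.~Michalakis, B.~Nachtergaele, R.~Sims, \emph{Automorphic equivalence within gapped phases of quantum lattice systems}, Comm. Math. Phys. 309 (2012), 835--871.

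\bibitem{CGLW} X.~Chen, Z.-C.~Gu, Z.-X.~Liu, X.-G.~Wen, \emph{Symmetry protected topological orders and the group cohomology of their symmetry group}, Phys. Rev. B 87 (2013), 155114.

\bibitem{EM} S.~Eilenberg, S.~MacLane, \emph{On the groups $H(\Pi,n)$, II}, Ann. of Math. 60 (1954), 49--139.

\bibitem{EN} D.~V.~Else, C.~Nayak, \emph{Classifying symmetry-protected topological phases through the anomalous action of the symmetry on the edge}, Phys. Rev. B 90 (2014), 235137.

\bibitem{FH} D.~S.~Freed, M.~J.~Hopkins, \emph{Reflection positivity and invertible topological phases}, Geom. Topol. 25 (2021), 1165--1330.

\bibitem{GK} L.~Ge, R.~Kadison, \emph{On tensor products of von Neumann algebras}, Invent. Math. 123 (1996), 453--466.

\bibitem{GNVW} D.~Gross, V.~Nesme, H.~Vogts, R.~F.~Werner, \emph{Index theory of one dimensional quantum walks and cellular automata}, Comm. Math. Phys. 310 (2012), 419--454.

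\bibitem{Ha} U.~Haagerup, \emph{The standard form of von Neumann algebras}, Math. Scand. 37 (1975), 271--283.

\bibitem{HM} P.~de la Harpe, D.~McDuff, \emph{Acyclic groups of automorphisms}, Comment. Math. Helv. 58 (1983), 48--71.

\bibitem{JY} M.~Ji, B.~Yang, \emph{Quantum cellular automata: the group, the space, and the spectrum}, arXiv:2602.16572.

\bibitem{JST} C.~Jones, N.~Sopenko, R.~Thorngren, \emph{Quantum cellular automata and invertible phases of matter}, arXiv:2608.26456.

\bibitem{KT} D.~M.~Kan, W.~P.~Thurston, \emph{Every connected space has the homology of a $K(\pi,1)$}, Topology 15 (1976), 253--258.

\bibitem{Ka} A.~Kapustin, \emph{Symmetry protected topological phases, anomalies, and cobordisms: beyond group cohomology}, arXiv:1403.1467.

\bibitem{KS} A.~Kapustin, N.~Sopenko, \emph{Local Noether theorem for quantum lattice systems and topological invariants of gapped states}, J. Math. Phys. 63 (2022), 091903.

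\bibitem{KSY} A.~Kapustin, N.~Sopenko, B.~Yang, \emph{A classification of invertible phases of bosonic quantum lattice systems in one dimension}, J. Math. Phys. 62 (2021), 081901.

\bibitem{KX} A.~Kapustin, S.~Xu, \emph{Higher symmetries and anomalies in quantum lattice systems}, preprint, 2025.

\bibitem{KaSh} K.~Kawagoe, W.~Shirley, \emph{Anomaly diagnosis via symmetry restriction in two-dimensional lattice systems}, preprint, 2025.

\bibitem{Ke} J.~Kellendonk, \emph{On the $C^*$-algebraic approach to topological phases for insulators}, Ann. Henri Poincar\'e 18 (2017), 2251--2300.

\bibitem{Ku} Y.~Kubota, \emph{Stable homotopy theory of invertible gapped quantum spin systems I: Kitaev's $\Omega$-spectrum}, preprint, 2025.

\bibitem{MS} D.~McDuff, G.~Segal, \emph{Homology fibrations and the ``group-completion'' theorem}, Invent. Math. 31 (1976), 279--284.

\bibitem{MO} A.~Moon, Y.~Ogata, \emph{Automorphic equivalence within gapped phases in the bulk}, J. Funct. Anal. 278 (2020), 108422.

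\bibitem{NO} P.~Naaijkens, Y.~Ogata, \emph{The split and approximate split property in 2D systems: stability and absence of superselection sectors}, Comm. Math. Phys. 392 (2022), 921--950.

\bibitem{NSY} B.~Nachtergaele, R.~Sims, A.~Young, \emph{Quasi-locality bounds for quantum lattice systems, I}, J. Math. Phys. 60 (2019), 061101.

\bibitem{O1} Y.~Ogata, \emph{A $\Z_2$-index of symmetry protected topological phases with time reversal symmetry for quantum spin chains}, Comm. Math. Phys. 374 (2020), 705--734.

\bibitem{O2} Y.~Ogata, \emph{An $H^3(G,\T)$-valued index of symmetry-protected topological phases with on-site finite group symmetry for two-dimensional quantum spin systems}, Forum Math. Pi 9 (2021), e13.

\bibitem{O3} Y.~Ogata, \emph{Classification of gapped ground state phases in quantum spin systems}, Proceedings of the International Congress of Mathematicians, 2022.

\bibitem{RW} O.~Randal-Williams, \emph{`Group-completion', local coefficient systems and perfection}, Q. J. Math. 64 (2013), 795--803.

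\bibitem{So1} N.~Sopenko, \emph{An index for two-dimensional SPT states}, J. Math. Phys. 62 (2021), 111901.

\bibitem{So2} N.~Sopenko, \emph{Reflection positivity and a refined index for 2d invertible phases}, arXiv:2509.01711.

\bibitem{Wa} J.~B.~Wagoner, \emph{Delooping classifying spaces in algebraic $K$-theory}, Topology 11 (1972), 349--370.

\end{thebibliography}

\end{document}
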